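# Revising the past: On file migration and replication with limited memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study distributed paging, in which many files are migrated and replicated in a network with $m$ memory slots in total. Bartal, Fiat and Rabani (STOC 1992) conjectured that its deterministic competitive ratio is $O(m)$ in every network. We prove this up to a polylogarithmic factor: there is a deterministic $O(m\log^7(m\Delta))$-competitive algorithm, where $\Delta$ is the aspect ratio. It uses no extra memory. The algorithm follows the work function of a relaxation in which files are anonymous, and it restores their identities by inserting constraints into the past. We also give a randomized $O(\log^2 m)$-competitive algorithm, which matches the known lower bound.

## 1 Introduction

Accessing a distant file is expensive, so it pays to move the file, or a copy of it, towards the processors that use it. For one file that can only be moved, this is the *file migration* problem [BS89]. Its deterministic competitive ratio for large files is at most 4 [BBM17].

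When there are many files, they compete for memory. Room for one file is made by evicting another, and the last copy of a file has to be stored somewhere. The resulting problem is called *distributed paging*, or *constrained file allocation*. It combines paging, file migration and the online Steiner tree problem. For general networks, even the order of growth of its deterministic ratio has been open since 1992.

### 1.1 The Model

There are $n\ge2$ processors and a metric $d$ on them. The ratio of the largest to the smallest distance is $\Delta$. Processor $p$ has $k_p\ge1$ slots, and $m=\sum_pk_p$. There are $f\le m$ files, each of size $D\ge1$. A *configuration* stores every file $F$ at a nonempty set $Q_F$ of processors, with at most $k_p$ files at $p$. Each step proceeds as follows.

1. A processor $p$ requests to read or write a file $F$.
2. The algorithm pays $d(p,Q_F)$ for a read. For a write, it pays the weight $\mathrm{St}(Q_F\cup\{p\})$ of a minimum Steiner tree.
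3. The algorithm chooses a new configuration. For each file, it pays $D$ times the weight of a lightest forest connecting every new location to some old one. Deletions are free.

An algorithm is *$c$-competitive* if its (expected) cost is at most $c\cdot\mathrm{OPT}+\gamma$, where $\gamma$ does not depend on the requests. The optimal offline algorithm OPT has the same memory. Adversaries are oblivious unless stated otherwise.

### 1.2 Previous Work

Bartal, Fiat and Rabani [BFR95] introduced the problem. They proved a deterministic lower bound of $\Omega(m)$, matched it on uniform networks, and conjectured that $O(m)$ is attainable in every network. Awerbuch, Bartal and Fiat [ABF93] obtained the randomized ratio $O(\log m)$ on uniform networks.

For general networks, the same authors [ABF98] achieved a ratio polylogarithmic in $n$ and the diameter, but their algorithm needs polylogarithmically more memory than OPT. If replication is forbidden, the randomized ratio $O(\log n\log m)$ follows from the work of Bartal [Bar96] and the embedding of [FRT04].

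Bubeck, Coester and Rabani [BCR23] proved a randomized lower bound of $\Omega(\log^2m)$ and noted that no matching upper bound was known. Their reads must be served locally, which our model enforces by repeating each read. We know of no published deterministic bound polynomial in $m$ for general networks without extra memory.

### 1.3 Our Contribution

**Theorem 1.** *Every network admits a deterministic $O(m\log^7(m\Delta))$-competitive algorithm for distributed paging.*

In particular, the deterministic ratio is $m\cdot\log^{O(1)}m$ whenever $\Delta$ is polynomial in $m$, for example in all unweighted networks. We do not prove the conjectured bound $O(m)$ itself.

**Theorem 2.** *Every network admits a randomized $O(\log n\log m)$-competitive algorithm for distributed paging.*

Since $n\le m$, the worst-case randomized ratio is $\Theta(\log^2m)$. Theorem 2 is also used in the last step of the proof of Theorem 1. Both theorems assert existence, and we make no claim about running time.

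### 1.4 Other Related Work

Section 2 adapts the quasiconvexity and duality arguments that Koutsoupias and Papadimitriou [KP95] developed for the $k$-server problem. It uses a parameterized work function algorithm, as in [Bur96]. Lemma 5 is a weighted form of Pym's linkage theorem [Pym69], and the sampling in Section 2.7 goes back to [Wes94, BFR95].

Section 3 follows the posterior distribution of OPT and then applies the minimax theorem, an approach also taken in [KMPS26]. Its architecture comes from a recent preprint on the $k$-server problem [Ope26]. This includes lazy tracking of posterior counts, slack depending on subtree sizes, and special treatment of a dominant child. That preprint may leave mass at inner nodes of a tree. Memory constraints require exact splits with two-sided guarantees, which we prove here. The rounding is of the kind used in [BBMN15].

## 2 Deterministic Algorithm Retroactive-Work-Function

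If we forget which file lies in which slot, offline solutions become single-commodity flows, and work function arguments apply. But an anonymous solution can cheat, as one occupied slot may impersonate several files in turn. To prevent this, we demand that recently requested files were all near their requesters *at one common earlier moment*. Such a demand is inserted into the past when the request arrives. It preserves the flow structure and costs OPT little.

### 2.1 Notation

We write $a\lesssim b$ if $a\le cb+\gamma$, where $c$ is an absolute constant and $\gamma$ does not depend on the requests.

An *HST* is a rooted tree whose leaves are the processors, all at the same depth. The edge above a node $v$ has length $e_v$, which depends only on the height of $v$ and grows by a factor of 16 with each unit of height. By [FRT04], there is a finitely supported distribution over HSTs $T$ such that $d\le d_T$ always and $\mathbb E\,d_T\le O(\log n)\cdot d$.

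Let $T(Q)$ be the set of non-root nodes whose subtree meets $Q$, and let $e(S)=\sum_{v\in S}e_v$. Any forest connecting $Q'$ to $Q$ has $d_T$-length at least $e(T(Q')\setminus T(Q))$. We call this quantity the *tree cost* of changing $Q$ to $Q'$.

We first solve the *strict variant* of the problem. There $D=1$ and serving is free, but the configuration chosen in a step must satisfy $p\in Q_F$ after a read and $Q_F=\{p\}$ after a write. Until Section 2.7, OPT refers to this variant.

**Theorem 3.** *The deterministic algorithm RWF defined below is $O(m\log^3(m\Delta)\log^2n)$-competitive for the strict variant.*

### 2.2 Algorithm Definition

Scale the metric so that the smallest distance is 4. Let $L=\lceil\log_2(m\cdot\mathrm{diam})\rceil=O(\log(m\Delta))$. RWF initially discards all but one copy of each file, and we regard the remaining copies as requests of step 0.

**Items.** An *item* is a pair $(p,F)$ that has been requested, and $p$ is its *home*. The most recently requested item of each file is *primary*. For any other item, its *gap* is the distance from its home to the nearest request for $F$ issued after its own last request. Its *rank* is $\lceil\log_2\text{gap}\rceil$.

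Items are alive or dead, and primary items are always alive. Each live item has a *level* in $\{0,\dots,L\}$, which is $L$ for the initial items. The level of a non-primary item will never exceed its rank. A live item of level at most $\ell$ is called *$\ell$-young*.

**Pockets and pebbles.** Each live non-primary item owns a *pocket*, an imaginary slot hanging below its home at depth $2^{\text{rank}}$. Real slots and processors have depth 0. The distance between two different places is the distance between their processors plus both depths. For multisets of places, $\mathrm{dist}$ denotes the cost of a cheapest perfect matching.

RWF maintains a set $X$ of slots, real or imaginary, occupied by identical *pebbles*. There is one pebble per live item. A pebble in a pocket means that the owner of the pocket is evicted.

**The script.** RWF also maintains a *script*, which is a sequence of the following operations.

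- *Open* or *close* a pocket. A pocket must be empty when it is closed.
- *Birth* at $p$: open a pocket of depth 0 at $p$, put a new pebble in it, and close it.
- *Death* with a list of points: distinct pebbles go to these points and disappear.
- *Checkpoint* with a list of points: distinct pebbles go to these points, and then return to slots.

A *plan* starts with pebbles on the initial copies and performs the script. Between operations it may move pebbles, which must occupy distinct slots. Its cost is the total distance moved. Let $W(X)$ be the least cost of a plan ending in $X$.

**Windows.** For each $\ell<L$, the steps are divided into *windows of level $\ell$*, each starting with its own checkpoint. Initially the script consists of empty checkpoints for levels $L-1,\dots,0$. The rules below ensure that a live item is $\ell$-young exactly when it was born in the current window of level $\ell$ or is listed in its checkpoint.

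A *partial plan* for this window starts at its checkpoint, with pebbles on the listed points only. It performs all later operations, and finally sends its pebbles to the homes of the $\ell$-young items, one to each. The window is *within budget* if it has a partial plan of cost at most $2^\ell/4$.

A *tick of level $\ell$* does the following.

1. All live items of rank at most $\ell$ die. We append a death listing their homes, and close their pockets.
2. New windows of levels $\ell,\dots,0$ begin. We append their empty checkpoints in this order.
3. The levels of the surviving items are raised to at least $\ell+1$.

A request at $p$ for $F$, whether read or write, is *recorded* as follows.

1. Update the ranks. Give each live item of $F$ a target, which is 0 for $(p,F)$ and the new rank for the others. If the level $j$ of an item exceeds its target $i$, *list* its home in the checkpoints of the current windows of levels $i,\dots,j-1$, and lower its level to $i$.
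2. Open the pockets required by the new ranks, and then close the obsolete ones.
3. If $(p,F)$ is not alive, append a birth at $p$ and give it level 0.

**A step.** RWF sets $\ell=-1$, meaning no tick. It tries a tick of level $\ell$ followed by recording the request. While this trial leaves a window of some level $j>\ell$ over budget, it undoes the trial, sets $\ell=j$, and tries again.

A fresh window has a partial plan of cost 0, since its young items belong to one file and thus have distinct homes. Hence all windows are within budget after every step.

RWF then moves its pebbles to a set $X'$ minimizing
$$W(X')+\tfrac12\,\mathrm{dist}(X+\text{births},\ X'+\text{deaths}),\tag{1}$$
where the births and deaths are those of this step. Let $M$ be the sum of these distances over all steps. By the triangle inequality, after each step
$$W(X)\le W(X'')+\tfrac12\,\mathrm{dist}(X,X'')\quad\text{for all }X''.\tag{2}$$
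Section 2.6 turns the pebble positions into configurations.

### 2.3 RWF Analysis: Preliminaries

A plan is a family of node-disjoint paths in a layered graph. Layers of slots alternate with layers of operations, and the nodes of births, deaths and checkpoints must be used. Plans are thus integral flows with unit node capacities.

The difference of two such flows decomposes into alternating paths and cycles. Adding any of these to the first flow gives a flow that lies between the two on every arc and node.

**Lemma 4.** *For $y\in X\setminus X'$ there is $z\in X'\setminus X$ with*
$$W(X-y+z)+W(X'-z+y)\le W(X)+W(X').$$

*Proof.* Decompose the difference of optimal plans for $X$ and $X'$. The path starting at $y$ ends at some $z\in X'\setminus X$. Add it to the first plan and subtract it from the second. ∎

**Lemma 5.** *Cut a plan $Z$ and a partial plan $Y$ at the same layer, where they end in node sets $X$ and $X_Y$. The plan $Z$ need not perform the operation of this last layer. Then there is a plan $Z'$, ending in this layer in a set $X'\supseteq X_Y$, with*
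$$\mathrm{cost}(Z')+\mathrm{dist}(X,X')\le\mathrm{cost}(Z)+2\,\mathrm{cost}(Y).$$

*Proof.* Decompose the difference between $Y$ and the part of $Z$ after the checkpoint where $Y$ starts. The plan $Z$ visits all starting nodes of $Y$, and both flows have the same intermediate births and deaths. So every path of the decomposition starts in $X\setminus X_Y$.

Add to $Z$ the paths that end in $X_Y\setminus X$. The result covers $X_Y$ and every node used by both flows, so it is a plan. Suppose these paths use arcs of $Y$ of total length $a$ and arcs of $Z$ of total length $b$. Then the cost changes by $a-b$, and $\mathrm{dist}(X,X')\le a+b$. ∎

### 2.4 RWF Analysis: Cost of OPT

A *period* of an item lasts from one of its requests to the next, or to the end of the input. Periods depend only on the requests.

**Lemma 6.** *Each period can be given a trajectory that starts at its home and stays in real slots until the period ends or is* abandoned. *Trajectories never share a slot, and primary items are never abandoned. Let the* weight *of a period be the length of its trajectory, plus its gap at the moment of abandonment, if any. Then the total weight $\Lambda$ satisfies $\Lambda\lesssim\log n\cdot\mathrm{OPT}$.*

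*Proof.* Fix an HST in which the tree cost of OPT is $O(\log n)\cdot\mathrm{OPT}$. We attach periods to distinct copies held by OPT.

In each step, first add the new copies of OPT, and then delete the discarded ones one by one. The period on a deleted copy moves to the remaining copy of its file that is nearest in the tree. Finally, the period started by the request is attached to the copy at the requester. Whenever two ongoing periods meet on a copy, the older one is abandoned.

The tree length of a move is twice the length of the edges that leave $T(Q_F)$ in that deletion. Each such edge has entered $T(Q_F)$ before. So the total tree length of the trajectories is $\lesssim$ the tree cost of OPT.

Now suppose period $i$ is abandoned on meeting period $j$. Let $v$ be the highest node that contains the home of $i$ and no later request for the file. The gap of $i$ is at most $4e_v$.

- If they meet outside $v$, then $i$ has crossed the edge above $v$. We charge that crossing.
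- Otherwise $j$, whose home is outside $v$, has crossed this edge, and we charge that crossing. Here $i$ is the last request in $v$ preceding $j$, so $v$ and $j$ determine $i$.

Each crossing is charged at most twice. ∎

Let $B$ be the sum of $2^\ell$ over all listings in checkpoints of level $\ell$ and all ticks of level $\ell$, plus the sum of $2^{\text{rank}}$ over all deaths of items.

**Lemma 7.** *The script has a plan of cost $O(L\Lambda)$. Moreover, $B\lesssim mL^2\Lambda$.*

*Proof.* The following plan works for any choice of ticks. The pebble of each live item follows the trajectory of its current period, and sits in the item's own pocket once the period is abandoned. The moves of a step are made after the new pockets are opened and before the old ones are closed. The pebble goes home for its death, and goes home and back for each checkpoint that lists it.

During a period of weight $x$, the pebble stays within distance $O(x)$ of its home. The depths of its successive pockets decrease geometrically. So apart from checkpoints, the period costs $O(x)$.

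The checkpoints in which the item is listed during the period, or by the request ending it, all lie inside the period. There is at most one per level. Indeed, after a listing that does not end the period, the level of the item equals its rank, and any tick that could raise the level kills the item. Hence the period costs $O(Lx)$ in total.

*Number of windows.* Consider a tick of level exactly $\ell$. In some trial, the ending window of level $\ell$, extended by the current step, was over budget. Restricting the plan above to the items listed or born in this extended window gives a partial plan. Its cost is $O(L)$ times the weight of the periods involved.

A period is involved only if the extended window contains the request that starts it, the request that ends it, or the request at which its rank first becomes at most $\ell$. Each request lies in at most two extended windows of level $\ell$. So each period is involved at most six times, and there are $O(L\Lambda/2^\ell)$ ticks of level $\ell$. Including higher ticks, there are $1+O(L\Lambda/2^\ell)$ windows of level $\ell$.

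*Listings.* All pockets that exist at a checkpoint of level $\ell$ are deeper than $2^\ell$. A partial plan within budget must therefore put all listed pebbles in real slots. So at most $m$ items are listed.

*Deaths.* An item of rank $j$ dies only when a window of level $j$ ends, and it is then $j$-young. At that moment, a partial plan within budget keeps its pebbles in real slots and in pockets of rank less than $j$. The owners of those pockets are $j$-young too. So at most $m$ of the $j$-young items have rank $j$.

Each window of level $\ell$ thus contributes $O(m2^\ell)$ to $B$. Summing over the levels completes the proof. ∎

### 2.5 RWF Analysis: Moving Pebbles

**Lemma 8.** $M\lesssim mL^2\Lambda$.

*Proof.* We make the changes to the script one at a time. For each, we exhibit a move of the pebbles and bound its *charge*, which is half its length plus the increase of $W(X)$. RWF minimizes (1) and $W\ge0$, so $M/2$ is at most the total charge. Opening a pocket, appending an empty checkpoint and placing a newborn pebble have no positive charge.

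*Listings.* Process the checkpoints from the highest level down, without moving $X$. Suppose the list of level $\ell<L-1$ grows. Take an optimal plan for $X$, and the partial plan of level $\ell+1$ that exists at the end of this step. Cut both at the checkpoint of level $\ell$ and apply Lemma 5. The new plan covers the enlarged list, and it can rejoin the old plan at extra cost $\mathrm{dist}(X,X')$, in the notation of that lemma. So $W(X)$ grows by at most $2^\ell$.

For $\ell=L-1$, a round trip of any unlisted pebble costs $O(2^\ell)$ per listed item.

*Deaths.* At a tick of level $\ell$, all dying items are $\ell$-young. Take the partial plan of the ending window, and keep only those final moves that lead to the homes of dying items. Lemma 5 gives a move of charge at most $2^\ell/2$.

Listings and deaths therefore have total charge $O(B)$.

*Closings.* For any place $y$, define
$$\Phi_y=\min_{X'}\Big(W(X')+\sum_{x\in X'}d(y,x)\Big)-\sum_{\text{live items}}d(y,\text{home}).$$
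This quantity never decreases. Listings only increase $W$. Appended moves cost at least the change in $\sum_x d(y,x)$, and births and deaths affect both sums equally. By Lemma 7, the total increase of $\Phi_p$ is $\lesssim L\Lambda$ for each processor $p$.

Suppose a pocket $y\in X$ is closed, and let $X'\not\ni y$ attain $\Phi_y$ after the closing. Take $z$ from Lemma 4, applied before the closing. The set $X'-z+y$ was then a candidate in the definition of $\Phi_y$. Hence the closing raises $\Phi_y$ by at least
$$d(y,z)+W(X-y+z)-W(X),$$
which is at least the charge of moving the pebble from $y$ to $z$.

Let $y$ hang below $p$ at depth $h$. There are as many pebbles as live items, so $\Phi_y\ge\Phi_p-2h$ always, and $\Phi_y=\Phi_p$ while $y$ does not exist. The charge is therefore at most the increase of $\Phi_p$ caused by the closing, plus
$$\min\{2h,\ \text{increase of }\Phi_p\text{ while }y\text{ was open}\}.\tag{3}$$
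The first terms sum to $\lesssim nL\Lambda$. It remains to sum (3), which is zero for the pockets used in births.

At the end of a step, $\Phi_p$ is $2m$-Lipschitz in $p$. Indeed, for any $X'$, the term of a pebble in a pocket cancels the term of the pocket's owner up to a constant. At most $m$ terms remain in each sum.

Consider a period with home $p$ and weight $x$. Let it start in step $t$, and end or be abandoned in step $u$. Its pockets closed after step $u$ have total depth $O(x)$. At most two of its pockets are open at once, so the others contribute at most $2(\Phi_p(u)-\Phi_p(t))$, where the argument denotes the end of a step. If its trajectory is at processor $q_s$ after step $s$, the Lipschitz bound gives
$$\Phi_p(u)-\Phi_p(t)\le4mx+\sum_{s=t+1}^{u}\big(\Phi_{q_{s-1}}(s)-\Phi_{q_{s-1}}(s-1)\big).$$
At most $k_q$ trajectories are at processor $q$ at any time. So the sum over all periods is $\lesssim m\Lambda+\sum_qk_qL\Lambda\lesssim mL\Lambda$. ∎

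### 2.6 RWF Analysis: Moving Files

After a step, call a live item *held* if it is primary or its pocket is not in $X$. The number of held items equals the number of real slots in $X$. We form $m$ *tokens*. Each held item gives a token with the item's home and level. Each real slot outside $X$ gives a token of level 0, whose home is the processor of that slot.

**Lemma 9.** *For each $\ell\le L$, the tokens of level at most $\ell$ can be placed in distinct real slots at total distance at most $2^\ell$ from their homes.*

*Proof.* This is trivial for $\ell=L$. For $\ell<L$, take a partial plan within budget. Let its final moves cost $b$ and the rest cost $a$. Lemma 5 and (2) give a set $X'$ that contains the slots from which the final moves start, with $\mathrm{dist}(X,X')\le4a$. So the $\ell$-young items can be matched into $X$ at cost at most $4a+b\le2^\ell$.

This matching uses only pockets of rank at most $\ell$. Their owners are $\ell$-young and not held. Start from a held $\ell$-young item and follow the matching. On reaching a pocket, continue with the partner of its owner. These paths are disjoint and end in real slots of $X$, so the triangle inequality bounds the total distance by $2^\ell$. The remaining tokens stay in their own slots outside $X$. ∎

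**Tokens in consecutive steps.** The multiset of token homes equals the multiset of real slots, plus the homes of live items, minus $X$, with every slot replaced by its processor. Hence we can identify old and new tokens so that their homes move by at most $M$ in total over all steps. An item held before and after a step keeps its token.

The level of a token can drop only if its item was listed, died, or stopped being held. In the first two cases, $2^{\text{old level}}$ is at most twice the corresponding term of $B$. Otherwise, it is at most the depth of the pocket that a pebble entered in this step. So the sum of $2^{\text{old level}}$ over all drops is $O(B+M)$.

**Placing tokens.** RWF keeps bijections $A_L,\dots,A_0$ from tokens to real slots, where $A_L$ is fixed. To *build* $A_j$, it starts from $A_{j+1}$ and moves the tokens of level at most $j$ to the slots given by Lemma 9. The tokens they displace go to the vacated slots along alternating paths, which at most doubles the distance moved.

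After each step, RWF finds the largest $\ell<L$, if any, for which one of the following holds:

- some token's level has dropped from above $\ell$ to at most $\ell$;
- the homes have moved by more than $2^\ell$ in total since $A_\ell$ was built.

It then rebuilds $A_\ell,\dots,A_0$ in this order.

Thus in $A_j$, the tokens of level at most $j$ are always within total distance $2^{j+1}$ of their homes. Consequently, changing $A_{j+1}$ into $A_j$ moves tokens by at most $10\cdot2^j$. In a rebuild, the old and the new $A_0$ are both within distance $20\cdot2^\ell$ of $A_{\ell+1}$. We charge this to the drop or to the movement of homes, the latter once per level. So the total movement of tokens in $A_0$ is
$$O(B+LM)\lesssim mL^3\Lambda.\tag{4}$$

**The configuration.** An item has a *copy* if it has been held after every step since its last request, and its file has not been written since that request. The copy lies in the slot that $A_0$ assigns to the item's token.

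Primary items have copies, so every file is stored. The requested item has level 0, so it is within distance $2<4$ of its home, and hence at its home. After a write, it has the only copy of its file. The configuration is therefore valid for the strict variant.

*Proof of Theorem 3.* RWF pays at most (4) for moving copies. If the requested item had no copy, it also pays for a *fetch* from the nearest copy in the previous configuration.

When a copy is lost because its item dies or stops being held, draw a *link* from its home to the later request that determines its gap. The links have total length $O(B+M)$.

Fix an HST. A fetch to $p$ costs at most $2\sum e_v$, summed over the nodes $v\in T(\{p\})$ that contain no copy of the file. Take such a $v$, and consider the last earlier request for the file in $v$. There is one, except once per node and file. The copy of that request has met one of three fates.

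- It moved out of $v$.
- It was lost and left a link. The link leads to a later request, so it leaves $v$.
- It was deleted by a write outside $v$. Then OPT has also had to bring the file into $v$ again.

Each such crossing of the edge above $v$ is charged once. RWF does not depend on the tree, so we may take the expectation over the random HST. The fetches then cost $\lesssim\log n\cdot(mL^3\Lambda+\mathrm{OPT})$. Lemma 6 completes the proof. ∎

### 2.7 From the Strict Variant to Distributed Paging

We use the following result of Ben-David et al. [BBK+94]. Suppose an online problem with finitely many answers has an $\alpha$-competitive randomized algorithm against adaptive online adversaries, and a $\beta$-competitive one against oblivious adversaries. Then it has a deterministic $\alpha\beta$-competitive algorithm.

*Proof of Theorem 1.* After serving a request, pass it to RWF with probability $1/D$, and adopt the configuration of RWF. Let $C$ be the cost of RWF on the passed requests. Our reconfigurations cost $DC$.

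Let $x_t$ be what RWF would pay if request $t$ were passed. It is determined before the coin flip, so $\mathbb E\sum_tx_t=D\,\mathbb EC$. A read costs us at most $x_t$, and a write at most $x_t+\mathrm{St}(Q_F)$.

The value $\mathrm{St}(Q_F)$ grows by at most what RWF pays for $F$, and it drops to zero at each passed write. Its sum over the passed writes is thus at most $C$. So its expected sum over all writes is at most $D\,\mathbb EC$. Our expected cost is therefore $\lesssim D\,\mathbb EC$.

The adversary's solution yields a strict solution for the passed requests. For each of them, swap the nearest copy of the file into the requester, delete the other copies if it is a write, and later undo these changes. This costs at most four times the adversary's service cost, which is also determined before the coin flip. Hence the expected strict optimum is at most $4/D$ times the adversary's expected cost.

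Our algorithm thus has ratio $O(m\log^3(m\Delta)\log^2n)$ against adaptive online adversaries. Multiplying by the ratio of Theorem 2 gives the claim. ∎

## 3 Randomized Algorithm for General Networks

Fix an HST. Extend the tree cost to the original problem by charging

- $e(T(\{p\})\setminus T(Q_F))$ for a read,
- $e(T(\{p\})\,\triangle\,T(Q_F))$ for a write,
- $D\cdot e(T(Q_F')\setminus T(Q_F))$ for a reconfiguration.

Each is at most the $d_T$-length of the corresponding path, tree or forest, multiplied by $D$ for reconfigurations. Conversely, the real costs are at most four times the tree costs. One factor of two pays for adding paths down to leaves, and the other for shortcutting inner nodes. So it suffices to be $O(\log m)$-competitive for the tree cost.

### 3.1 Notation

We first assume that the input is drawn from a known distribution on sequences of a fixed length. Additive constants will not depend on the distribution or the length.

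Let $\mathcal F_t$ consist of the first $t$ requests. A process is *online* if its value at time $t$ is determined by $\mathcal F_t$. A *hidden* process may depend on the whole input. All processes will be bounded in terms of the network. Define
$$V(x)=\mathbb E\sum_t|x_t-x_{t-1}|,\qquad \mathrm{Dr}(x)=\mathbb E\sum_t\big|\mathbb E[x_t-x_{t-1}\mid\mathcal F_{t-1}]\big|\le V(x).$$

For a hidden integer process $N\ge0$, let $z_j=\Pr[N_t\ge j\mid\mathcal F_t]$ for $j\ge1$. Then $\sum_j\mathrm{Dr}(z_j)\le V(N)$. With $s(z)=3z^2-2z^3$ and $\theta\in[0,1]$, put
$$U^+_\theta(N)=\sum_j\big(s(z_j)+(2+\theta)z_j(1-z_j)^2\big),$$
$$U^-_\theta(N)=\sum_j\big(s(z_j)-(2+\theta)z_j^2(1-z_j)\big).$$
Expanding shows that $U^+_0$ and $U^+_1$ are the expected maxima of two and three independent samples of $N_t$ given $\mathcal F_t$. Likewise, $U_0^-$ and $U_1^-$ are the expected minima. Hence $U^+_\theta$ is subadditive and $U^-_\theta$ is superadditive.

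An online process $y$ is *$\theta$-plausible* for $N$ if $U^-_\theta(N)\le y\le U^+_\theta(N)$ at all times. This is preserved under shifts and reflections of $N$ and $y$. If $N$ is a bit with posterior mean $z$, plausibility gives
$$y\le3z,\qquad1-y\le3(1-z).\tag{5}$$

### 3.2 Splitting a Count

**Lemma 10.** *There is an online process $a$ with $|a-\sum_js(z_j)|\le\sum_jz_j^2(1-z_j)^2$ and $V(a)\lesssim V(N)$.*

*Proof.* For each $z=z_j$ keep an estimate $\hat z$, and let $a$ be the sum of the values $s(\hat z)$. Put $g=z(1-z)$ and $\eta=|z-\hat z|$. Reset $\hat z$ to $z$ whenever $|s(z)-s(\hat z)|>g^2$.

We have $|s(z)-s(\hat z)|\le6\eta(g+\eta)$. So a reset has $g<7\eta$, and it changes $a$ by at most $48\eta^2$. The bounded process $2\hat zz-\hat z^2$ changes in step $t$ by $2\hat z_{t-1}(z_t-z_{t-1})$, plus $\eta^2$ if there is a reset. The expected sum of $\eta^2$ over the resets is therefore at most $2\,\mathrm{Dr}(z)+2$. ∎

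In the next two lemmas, $\mu_i>0$ are weights with sum 1, $\lambda_i=\log_2(1/\mu_i)$, and $\varepsilon>0$.

**Lemma 11.** *Let $x_i\ge0$ be online processes with sum $Z$, and let $\varepsilon\lambda_i\le1/4$ for all $i$. There is an online probability vector $\pi$ with $Z\pi_i\le(1+6\varepsilon\lambda_i)x_i$ and*
$$\mathbb E\sum_tZ_t\|\pi_t-\pi_{t-1}\|_1\lesssim\varepsilon^{-1}\sum_i\mathrm{Dr}(x_i).$$

*Proof.* Let $\mu_1$ be the largest weight, so $\lambda_i\ge1$ for $i>1$. Write $q_i=x_i/Z$. For $i>1$, put $\alpha_i=\varepsilon\lambda_i$ and $\delta_i=\mu_i^2/4$. Keep an estimate $\hat q_i$, initially zero, and reset it to $q_i$ whenever $Z>0$ and $|q_i-\hat q_i|>\alpha_i(q_i+\delta_i)$. Then $\sum_i\hat q_i\le2$.

Drop the index, and let $h(q)=(q+\delta)\ln(1+q/\delta)-q$. Consider the bounded process
$$h'(\hat q)\,x+\big(h(\hat q)-\hat qh'(\hat q)\big)Z.$$
The coefficient of $x$ lies in $[0,3\lambda]$, and that of $Z$ in $[-\hat q,0]$. Since $h''(q)=1/(q+\delta)$, a reset of size $\eta$ raises the process by at least
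$$\frac{Z\eta^2}{2(q+\delta+\eta)}\ge\frac{\alpha Z\eta}4.$$
Take expectations, divide by $\alpha_i/4$, and sum over $i$. This gives
$$\mathbb E\sum_tZ_t\|\hat q_t-\hat q_{t-1}\|_1\lesssim\varepsilon^{-1}\Big(\sum_i\mathrm{Dr}(x_i)+\mathrm{Dr}(Z)\Big),$$
and $\mathrm{Dr}(Z)\le\sum_i\mathrm{Dr}(x_i)$.

Let $c_i=(1+4\alpha_i)(\hat q_i-\alpha_i\delta_i)^+$. When $Z>0$,
$$(1+2\varepsilon)q_i-\varepsilon\mu_i\le c_i\le(1+6\alpha_i)q_i.$$
Set $\pi_i=c_i/\max\{1,\sum_{j>1}c_j\}$ for $i>1$, and give the rest to $\pi_1$. This is an $O(1)$-Lipschitz function of $\hat q$. Finally,
$$1-\sum_{i>1}c_i\le q_1-2\varepsilon(1-q_1)+\varepsilon(1-\mu_1).$$
The right side is at most $q_1$ if $q_1\le1/2$. Otherwise it is at most $(1+2\varepsilon\lambda_1)q_1$, as $1-\mu_1\le\lambda_1$. ∎

**Lemma 12.** *Let $y$ be $\theta$-plausible for $N=\sum_iN_i$, and let $\theta_i=\theta+24\varepsilon\lambda_i\le1$. There are online processes $y_i$ with sum $y$, such that $y_i$ is $\theta_i$-plausible for $N_i$ and*
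$$\sum_iV(y_i)\le V(y)+O(1/\varepsilon)\sum_iV(N_i)+\gamma.$$

*Proof.* Take $a_i$ from Lemma 10, and let $x_i=U^+_\theta(N_i)-a_i$. Let $G_i=\sum_jz_j(1-z_j)^2$ for the posterior of $N_i$. Then $0\le x_i\le4G_i$, and so
$$a_i+(1+6\varepsilon\lambda_i)x_i\le U^+_{\theta_i}(N_i).\tag{6}$$

The summand of $U^+_\theta$ is a concave, 3-Lipschitz function of $z_j$ with values in $[0,1]$. Its conditional expected increment is at most three times the absolute conditional expected increment of $z_j$. Its value of $\mathrm{Dr}$ is therefore at most $6\,\mathrm{Dr}(z_j)+1$. It follows that $\mathrm{Dr}(x_i)\lesssim V(N_i)$.

Symmetric statements hold for $x_i'=a_i-U^-_\theta(N_i)$. Let $\pi$ and $\pi'$ be given by Lemma 11 for $x$ and $x'$. With $\sigma=y-\sum_ia_i$, set
$$y_i=a_i+\sigma^+\pi_i-\sigma^-\pi_i'.$$
By sub- and superadditivity, $\sigma^+\le\sum_ix_i$ and $\sigma^-\le\sum_ix_i'$. Plausibility now follows from (6) and its mirror image.

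In step $t$, the $y_i$ change in total by at most the change of $y$, plus twice the changes of the $a_i$, plus $\sigma_t^+\|\pi_t-\pi_{t-1}\|_1+\sigma_t^-\|\pi'_t-\pi'_{t-1}\|_1$. Lemmas 10 and 11 bound the last terms. ∎

A *rounding* of a number $y$ is a random variable with values in $\{\lfloor y\rfloor,\lceil y\rceil\}$ and mean $y$.

**Lemma 13.** *Fix the input. Let $y=\sum_iy_i$, with all $y_i$ integral at time 0, and let $Y$ be an online rounding of $y$. One can generate online roundings $Y_i$ of $y_i$ with sum $Y$, such that in every step*
$$\sum_i\mathbb E|Y_{i,t}-Y_{i,t-1}|\le7\eta,\quad\text{where }\eta=\mathbb E|Y_t-Y_{t-1}|+\sum_i|y_{i,t}-y_{i,t-1}|.$$

*Proof.* Consider random integer vectors with sum $Y_t$ and means $y_{i,t}$. The *imbalance* of such a vector is the expected sum of the distances of its coordinates from the intervals $[\lfloor y_{i,t}\rfloor,\lfloor y_{i,t}\rfloor+1]$.

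Couple each old $Y_i$ monotonically with a rounding of $y_{i,t}$, and correct the sum in the first coordinate. This gives a vector with expected movement at most $2\eta$ and imbalance at most $\eta$. Among the vectors with entries in a sufficiently large finite range, choose one minimizing the expected movement plus five times the imbalance. The minimum is at most $7\eta$.

Suppose its imbalance is positive. Then for some $i$ there are outcomes $\omega,\omega'$ such that moving a unit of coordinate $i$ from $\omega$ to $\omega'$ reduces the sum of their distances by at least one. In these outcomes coordinate $i$ differs by at least 2, while the sums differ by at most 1. So some coordinate $j$ is larger in $\omega'$ than in $\omega$. Moving a unit of $j$ in the opposite direction does not increase the distances, by convexity.

Perform both moves on equal small probability masses. This preserves sums and means, adds at most 4 per unit of mass to the movement, and contradicts minimality. Hence the imbalance is zero, and the coordinates are roundings. We sample them conditionally on the old vector and $Y_t$. ∎

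### 3.3 Algorithm Definition

Let the hidden bit $b_{v,F}$ say whether OPT stores $F$ below $v$ when it serves the current request. Let $v$ have $n_v$ leaves and $m_v$ slots below it, and let $u$ range over its children. Define
$$H_v=m_v-\sum_Fb_{v,F},\qquad R_{v,F}=\sum_ub_{u,F}-b_{v,F},\qquad R_v=\sum_FR_{v,F}.$$
These nonnegative integers satisfy

- (a) $H_v=R_v+\sum_uH_u$,
- (b) $R_v=\sum_FR_{v,F}$,
- (c) $R_{v,F}+1=(1-b_{v,F})+\sum_ub_{u,F}$,
- (d) $m_u-H_u=\sum_Fb_{u,F}$.

**Counts.** Start from the constant $H_{\text{root}}=m-f$, with $\theta=0$. Apply Lemmas 12 and 13 to these identities from the top down.

In (a), give $H_u$ the weight $(2n_u-1)/(2n_v-1)$ and give $R_v$ the rest. If $v$ has only one child, then $R_v=0$ and we copy the value. Use equal weights in (b), (c) and (d). Along any chain of splits, the weights multiply to at least $1/(4m^3)$. So $\varepsilon=1/(24\log_2(4m^3))$ keeps every $\theta$ at most 1.

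Denote rounded values by hats, and put $K_v=m_v-\hat H_v$. Then $K_{\text{root}}=f$, every leaf has $K_p\le k_p$, and $\sum_uK_u=K_v+\hat R_v$.

Draw $\rho$ once, uniformly from $[1/2,1]$. Call $(u,F)$ *wanted* if its rounded bits from (c) and (d) both equal 1, and its fractional value from (d) is at least $\rho$. Let $z$ be the posterior mean of $b_{u,F}$. By (5),
$$\Pr[(u,F)\text{ is not wanted}\mid\mathcal F_t]\le12(1-z),\qquad\text{and wanted pairs have }z\ge1/6.\tag{7}$$

**Reservations.** Let $S_{\text{root}}$ contain all files. For a child $u$ of $v$, put $F$ in $S_u$ if $(u,F)$ is wanted, with one exception: if $F\notin S_v$, skip the first such child in a fixed order. Then $|S_u|\le K_u$. Also, $F$ belongs to at most $\hat R_{v,F}+[F\in S_v]$ of the sets $S_u$.

Call $(v,F)$ an *end* if $F$ is in $S_v$ but in no $S_u$. Each end at an inner node sends a *parcel* down to a leaf. We route parcels so that at most $K_v-|S_v|$ of them enter $v$ from above.

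This is possible by induction. The number of ends at $v$ plus $\sum_u|S_u|$ is at most $|S_v|+\hat R_v$. So at most $\sum_u(K_u-|S_u|)$ parcels have to be forwarded from $v$. Routing is lazy: a parcel keeps its child of $v$ unless that child is over its quota, in which case only the excess is rerouted.

**Copies.** Pairs at the root are *active*. A pair $(u,F)$ with $F\in S_u$ is active if it was active in the previous step or its parent pair is active now. Each active end stores a copy of its file, at its own leaf or at the leaf reached by its parcel.

The capacities are respected. Every active pair has an active end at or below it, so every file is stored.

### 3.4 Analysis

**Movement.** Let $\beta_h$ be the sum of $V(b_{v,F})$ over all files and all nodes of height $h$. Then $\beta_{h+1}\le\beta_h$. Consider the variables produced by (a)–(c) at height $h+1$ and by (d) at height $h$. By Lemma 12, their fractional values have total variation $\lesssim\log m\sum_{g\ge h}\beta_g$. By Lemma 13, their rounded values have expected total variation
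$$\lesssim\log m\sum_{g\ge h}7^{g-h}\beta_g.\tag{8}$$
The same bound holds for the changes of wanted pairs at height $h$.

The number of changes in the sets $S_u$ is at most the number of changes in $S_v$, plus a constant times the changes of wanted pairs at the children. The number of new parcel entries into the children of $v$ is at most the number of new entries into $v$, plus a constant times the changes in $S_v$, $S_u$ and $K_u$. By induction from the root, both numbers, summed over height $h$, also obey (8).

A node enters $T(Q_F)$ only in one of three ways:

- it has just become active;
- a parcel has just been routed into it;
- it lies on the parcel path of an end $v$ that has just become active, and this path is shorter than $e_v$.

A pair becomes active at most once per stay of $F$ in $S_v$. Multiply (8) by the edge length at height $h$ and sum over $h$. Since $7<16$, the expected reconfiguration cost is $\lesssim\log m$ times that of OPT.

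**Service.** Serving a request from the previous configuration instead of the new one adds at most the length of the edges that change. As $D\ge1$, these additions sum to $\lesssim$ the reconfiguration cost. So consider the new configuration and a request for $F$ at $p$.

Walk from the root towards $p$ along active pairs. If the walk stops early, the next node $u$ is not wanted, and a read costs at most $2e_u$. By (7), the expected cost is at most 24 times the conditional expected read cost of OPT.

A write also pays for $T(Q_F)\setminus T(\{p\})$, which has three parts.

- Active nodes and their ancestors. These have posterior mean at least $1/6$, so OPT pays for each with at least that probability.
- Parcel paths from ends $v$ off the path to $p$. Each is shorter than $e_v$, which is already counted.
- Parcel paths from ends on the path to $p$. The next node $u$ on that path is then not wanted, and the parcel path has length at most $2e_u$.

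By (7), the expected write cost is also within a constant factor of that of OPT.

*Proof of Theorem 2.* Fix an HST and an input length. For every input distribution, we have an algorithm with expected tree cost at most $O(\log m)\cdot\mathbb E\,\mathrm{OPT}+\gamma$. There are finitely many inputs and deterministic algorithms. By the minimax theorem, one randomized algorithm satisfies this bound on every input of that length. It also does so on shorter inputs, since these can be extended by reads that are free for OPT.

Describe these algorithms by their conditional probabilities of the next configuration after each history. There are countably many histories, so a subsequence converges pointwise as the length grows. The limit satisfies the bound on all inputs, because $\gamma$ does not depend on the length. Running it on the random HST loses a further factor of $O(\log n)$. ∎

## 4 Conclusions

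Without extra memory, distributed paging has worst-case randomized ratio $\Theta(\log^2m)$, and deterministic ratio $m$ up to a factor polylogarithmic in $m\Delta$. Removing this factor, or only its dependence on $\Delta$, remains open, as does finding efficient algorithms with these guarantees. Retroactive constraints may also help in other online problems that differ from a single-commodity flow only in the identities of the moving objects.

## References

- [ABF93] B. Awerbuch, Y. Bartal, A. Fiat. Heat & Dump: Competitive distributed paging. FOCS 1993.
- [ABF98] B. Awerbuch, Y. Bartal, A. Fiat. Distributed paging for general networks. *J. Algorithms* 28(1), 1998.
- [Bar96] Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
- [BBK+94] S. Ben-David, A. Borodin, R. Karp, G. Tardos, A. Wigderson. On the power of randomization in on-line algorithms. *Algorithmica* 11, 1994.
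- [BBM17] M. Bienkowski, J. Byrka, M. Mucha. Dynamic beats fixed: On phase-based algorithms for file migration. ICALP 2017; arXiv:1609.00831.
- [BBMN15] N. Bansal, N. Buchbinder, A. Mądry, J. Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. *J. ACM* 62(5), 2015.
- [BCR23] S. Bubeck, C. Coester, Y. Rabani. The randomized $k$-server conjecture is false! STOC 2023; arXiv:2211.05753.
- [BFR95] Y. Bartal, A. Fiat, Y. Rabani. Competitive algorithms for distributed data management. *JCSS* 51(3), 1995; STOC 1992.
- [BS89] D. Black, D. Sleator. Competitive algorithms for replication and migration problems. Technical Report CMU-CS-89-201, 1989.
- [Bur96] W. Burley. Traversing layered graphs using the work function algorithm. *J. Algorithms* 20(3), 1996.
- [FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *JCSS* 69(3), 2004.
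- [KMPS26] T. Kesselheim, M. Molinaro, K. Patton, S. Singla. Online algorithms via minimax and posterior matching. arXiv:2608.01616.
- [KP95] E. Koutsoupias, C. Papadimitriou. On the $k$-server conjecture. *J. ACM* 42(5), 1995.
- [Ope26] OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, 2026.
- [Pym69] J. S. Pym. The linking of sets in graphs. *J. London Math. Soc.* 44, 1969.
- [Wes94] J. Westbrook. Randomized algorithms for multiprocessor page migration. *SIAM J. Comput.* 23(5), 1994.
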